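\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Cy}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\tri}{|\!|\!|}
\allowdisplaybreaks

\begin{document}
\title[Energy diffusion with velocity noise]{Macroscopic energy diffusion for an anharmonic chain with noise on the velocities}
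\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a chain of anharmonic oscillators with an energy conserving noise that may act on the velocities alone, for instance by random changes of sign. We prove that in the diffusive scaling the equilibrium fluctuations of the conserved quantities converge to the Ornstein--Uhlenbeck process of the linearized heat equation, with a diffusivity given by a variational formula. The potential has bounded second derivative and need not be convex or symmetric. The theorem of Olla and Sasada, which requires noise on the positions and an almost harmonic potential, is a special case. In the proof, a commutator estimate takes the place of the spectral gap and of the sector condition.
\end{abstract}
\maketitle

\section{Introduction}

How the heat equation emerges from the motion of many interacting particles is a basic question of non-equilibrium statistical mechanics \cite{BLR}. The usual testing ground is a chain of oscillators of unit mass. If $p_x$ is the velocity of particle $x$, $r_x$ the stretch of the spring to its left and $V$ the potential of a spring, the equations of motion and the energy of the particle are
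\[
\dot r_x=p_x-p_{x-1},\qquad \dot p_x=V'(r_{x+1})-V'(r_x),\qquad \E_x=\tfrac12p_x^2+V(r_x).
\]
To make the problem tractable one adds a noise that conserves energy and destroys momentum. The simplest noises act on the velocities only. They reverse each velocity at the times of a Poisson clock \cite{BO11}, or they rotate pairs of neighbouring velocities \cite{BO05}. They also conserve the total stretch. For flips of rate $\gamma$ the expected macroscopic equations, in terms of the tension $\tau$ and the temperature $T$, are (see \cite[Section 3.3]{Ol})
\begin{equation}\label{macro}
\partial_t r=\frac1{2\gamma}\partial_u^2\tau,\qquad
\partial_t e=\partial_u(\kappa\,\partial_uT)+\frac1{4\gamma}\partial_u^2\tau^2 .
\end{equation}

For harmonic chains, equilibrium fluctuations and hydrodynamic limits have been obtained by explicit computations \cite{FNO,Be,KOS18,KOS26}. For anharmonic chains with noise on the velocities much less is known. Stationary states were classified in \cite{FFL}, and Bernardin and Olla \cite{BO11} proved that the Green--Kubo formula converges for flips. With a noise that also conserves momentum, fluctuations were studied in the Euler scaling \cite{OX} and for vanishing anharmonicity \cite{HO}.

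The closest result to ours is due to Olla and Sasada \cite{OS}. They proved diffusive equilibrium fluctuations of the energy for a noise that moves the stretches as well as the velocities. Their potential is even and satisfies $0<\delta_-\le V''\le\delta_+$ with $\delta_-/\delta_+>(3/4)^{1/16}$, so its curvature varies by less than two percent. They use Varadhan's non-gradient method \cite{Va,KL}, which has also been applied to purely stochastic energy models \cite{He,LOS}. That method needs a spectral gap for the noise on microcanonical surfaces and a sector condition. As explained in \cite[Section 3.2]{Ol}, these requirements exclude noises acting on the velocities only. Even for a disordered harmonic chain, Erignoux and Simon \cite{ES} add a second noise to the flips. To our knowledge \cite{OS} has remained the only diffusive limit of this kind for a fixed anharmonic potential; see the introduction of \cite{KOS26}.

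In this article we remove the noise on the positions, together with the symmetry, the convexity and the bound on $\delta_-/\delta_+$. We treat any combination of flips, rotations and the noise of \cite{OS}, and prove that the fluctuation fields of the conserved quantities converge to Ornstein--Uhlenbeck processes. For example, take flips alone and an even potential, possibly with several wells. Then at zero tension the field $N^{-1/2}\sum_x(\E_x(N^2t)-\la\E_0\ra)\delta_{x/N}$ converges to the stationary solution of
\begin{equation}\label{spde}
\partial_t\Y=D_e\,\partial_u^2\Y+\sqrt{2D_e\chi}\;\partial_u\dot B,
\end{equation}
where $\chi$ is the variance of $\E_0$ and $\dot B$ is a space-time white noise. For general $V$ the drift of the limit is the linearization of \eqref{macro}.

The difficulty is that a noise on the velocities vanishes on every function of the stretches, so there is neither a gap nor a sector condition. We study the resolvent equation for one Fourier mode. Its solution comes with an $L^2$ bound of the size that a spectral gap would give. The noise controls the part that is odd in the velocities, and the equation then controls the Liouville operator $A$ applied to the even part. To identify the limit we must cut this solution into a local function and keep these bounds. The usual cut, a conditional expectation on a box, creates boundary terms with derivatives that the noise does not control. We use instead a function of the operator
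\[
\M=\sum_xe^{|x|}\big(\partial_{r_x}^*\partial_{r_x}+\partial_{p_x}^*\partial_{p_x}\big),
\]
which smooths each variable more strongly the further it is from the origin. The commutator $[\M,A]$ is bounded, as a quadratic form, by $\M$ itself, and each of its terms reverses the parity of one velocity. These two facts give exactly the bound that is needed (Lemma \ref{lem:comm}).

Several ingredients have antecedents. The approximation of closed forms by local functions is Varadhan's idea \cite{Va}. Giunti, Gu and Mourrat \cite{GGM} prove a Caccioppoli inequality by averaging conditional expectations over the size of a box, and \cite{GMN} studies fluctuations of reversible systems by homogenization. Estimates for the commutator of a vector field with a smoothing operator go back to DiPerna and Lions \cite{DL}, and ours is close in spirit to the semigroup version of Ambrosio and Trevisan \cite{AT}. The splitting of a resolvent by parity is used in \cite{BO11}. Section \ref{sec:cons} uses the Lie bracket argument of \cite{FFL}, applied to what is called a pseudolocal charge in \cite{Do}.

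Our results concern equilibrium fluctuations, and we do not derive the nonlinear equations \eqref{macro}. Pinned chains and potentials with unbounded $V''$ are not covered. For flips alone we prove that $\kappa$ is strictly positive only for convex potentials.

Section \ref{sec:model} states the results. Section \ref{sec:strategy} reduces the main theorem to two lemmas, which are proved in Sections \ref{sec:res} and \ref{sec:tight} in the setting of Section \ref{sec:hilbert}. The first of them relies on the commutator estimates and the localization of Sections \ref{sec:comm} and \ref{sec:closed}, and on the classification of conserved quantities in Section \ref{sec:cons}. The diffusion coefficient is studied in Section \ref{sec:coeff}.

\section{Model and results}\label{sec:model}

Let $\T=\R/\Z$, $\T_N=\Z/N\Z$ with $N\ge3$, and $\Omega_N=(\R^2)^{\T_N}$. Consider the vector fields
\[
X_x=p_x\partial_{r_x}-V'(r_x)\partial_{p_x},\qquad
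Y_x=p_x\partial_{r_{x+1}}-V'(r_{x+1})\partial_{p_x},
\]
\[
R_x=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x},\qquad A_x=X_x-Y_x .
\]
Let $\sigma_x$ be the operator induced by $p_x\mapsto-p_x$, and let $\pi_x=(1-\sigma_x)/2$. Given $\gamma_1,\gamma_2,\gamma_3\ge0$, not all zero, the generator is $L_N=A_N+S_N$, where $A_N=\sum_{x\in\T_N}A_x$ and
\[
S_N=\sum_{x\in\T_N}\Big\{\frac{\gamma_1}2\big(X_x^2+Y_x^2\big)+\frac{\gamma_2}2R_x^2+\gamma_3(\sigma_x-1)\Big\}.
\]
The three terms are the noise of \cite{OS}, the rotations and the flips. Our assumptions on the potential are the following.
\begin{enumerate}[(V1)]
\item $V$ is smooth, $\sup|V''|<\infty$, and $V''\ne0$ almost everywhere.
\item $\liminf_{|r|\to\infty}\operatorname{sgn}(r)V'(r)>0$.
\item Only when $\gamma_2=\gamma_3=0$: there are $r_*\in\R$ and $\delta>0$ such that $(r-r_*)V'(r)\ge\delta(r-r_*)^2$ for all $r$.
\end{enumerate}

Fix $\beta>0$ and let $\nu$ be the product probability measure on $\Omega=(\R^2)^\Z$ with marginals proportional to $e^{-\beta\E_x}dr_xdp_x$. All its moments are finite. We write $\la f\ra=\int f\,d\nu$ and $\la f,g\ra=\int f\bar g\,d\nu$, and $\|\cdot\|$ is the norm of $L^2(\nu)$. We identify $\T_N$ with $\Lambda_N=\Z\cap(-N/2,N/2]$, so that a function on $\Omega_N$ is also a local function on $\Omega$. The operators $A$ and $S$ without index are the sums over $x\in\Z$. The operator $A_N$ is antisymmetric, and with
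\[
\nabla_x=\big(\sqrt{\gamma_1/2}\,X_x,\ \sqrt{\gamma_1/2}\,Y_x,\ \sqrt{\gamma_2/2}\,R_x,\ \sqrt{2\gamma_3}\,\pi_x\big)
\]
we have
\[
\la-S_Nf,g\ra=\D_N(f,g):=\sum_{x\in\T_N}\la\nabla_xf,\nabla_xg\ra,\qquad \D_N(f):=\D_N(f,f).
\]

Let $\omega_t$ be the stationary Markov process with generator $N^2L_N$ and marginal $\nu$. It is built from a stochastic flow of smooth vector fields and from flips. These preserve the total energy, whose sublevel sets are compact. Hence the process exists for all times and its semigroup preserves $C_c^\infty(\Omega_N)$. A dense invariant subspace of the domain is a core \cite[Proposition 1.3.3]{EK}, so $C_c^\infty(\Omega_N)$ is a core in $L^2(\nu)$. The same holds for the reversed process, whose generator is $N^2(S_N-A_N)$.

Put $\bar\E=\E_0-\la\E_0\ra$ and $\bar r=r_0-\la r_0\ra$. The space of conserved densities is
\[
\mathfrak E=\operatorname{span}\{\bar\E\}\ \text{ if }\gamma_1>0,\qquad
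\mathfrak E=\operatorname{span}\{\bar\E,\bar r\}\ \text{ if }\gamma_1=0,
\]
with the scalar product of $L^2(\nu)$. Let $\tau_x$ be the shift and $h_x=\tau_xh$. For $h\in\mathfrak E$,
\begin{equation}\label{conserve}
\nabla_0(h_0+h_1)=0,\qquad Ah_0=\tau_{-1}W^h-W^h,
\end{equation}
where $W^h$ is linear in $h$, $W^{\bar\E}=-p_0V'(r_1)$ and $W^{\bar r}=-p_0$.

Let $\Cy$ be the linear span of the spaces $C_c^\infty(\R^{2\Lambda})$, $\Lambda\subset\Z$ finite. A function is called even or odd according to its behaviour under the reversal $\Theta$ of all velocities. For local $F$ let $\Gamma_F=\sum_{x\in\Z}\tau_xF$. This sum is formal, but $\nabla_0\Gamma_F$ is a finite sum. For local $f,g$, one of which is centered, let $\lla f,g\rra=\sum_{x\in\Z}\la\tau_xf,g\ra$. For odd local $g$ let
\[
\tri g\tri_{-1}=\sup\big\{|\lla g,G\rra|:\ G\in\Cy\text{ odd},\ \|\nabla_0\Gamma_G\|\le1\big\}.
\]
For $h\in\mathfrak E$ define
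\begin{equation}\label{K}
K(h)=\inf_{F\in\Cy\text{ even}}\Big\{\|\nabla_0(h_1+\Gamma_F)\|^2+\tri W^h+AF\tri_{-1}^2\Big\}.
\end{equation}
We show in Section \ref{sec:hilbert} that $K$ is a finite nonnegative quadratic form. The diffusion matrix is the symmetric operator $D$ on $\mathfrak E$ with $\la Dh,h\ra=K(h)$. Let $(h^a)$ be an orthonormal basis of $\mathfrak E$ with $Dh^a=D_ah^a$. The fluctuation fields are
\[
\Y^{N,a}_t(H)=\frac1{\sqrt N}\sum_{x\in\T_N}H(x/N)\,h^a_x(\omega_t),\qquad H\in C^\infty(\T).
\]
They take values in the Sobolev space $\mathfrak H_{-k}$, whose norm is given by $\|\Y\|_{-k}^2=\sum_{n\in\Z}(1+n^2)^{-k}|\Y(e^{2\pi\ii n\cdot})|^2$.

\begin{theorem}\label{thm:main}
Assume (V1)--(V3), and let $T>0$ and $k>3/2$. As $N\to\infty$ the fields $\Y^{N,a}$ converge jointly in law, in $C([0,T],\mathfrak H_{-k})$, to independent centered stationary Gaussian processes $\Y^a$ with
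\[
\mathbb E\big[\Y^a_t(H)\Y^a_0(G)\big]=\int_\T G\,e^{tD_a\partial_u^2}H\,du,\qquad t\ge0 .
\]
\end{theorem}

\begin{theorem}\label{thm:coeff}
Let $\kappa=\beta^2K(\bar\E)$ be the thermal conductivity.
\begin{enumerate}[(i)]
\item If $\gamma_1=0$, then for $a,b\in\R$
\[
K(a\bar r+b\bar\E)=\frac{a^2}{\beta(\gamma_2+2\gamma_3)}+\frac{\kappa\,b^2}{\beta^2}.
\]
\item We have $\kappa>0$ if $\gamma_1+\gamma_2>0$. The same holds for flips alone if $\inf V''>0$ and every derivative of $V$ has polynomial growth.
\end{enumerate}
\end{theorem}

If $V$ is even then $\la\bar r,\bar\E\ra=0$. So in both cases of the next statement $\bar\E$ is an eigenvector of $D$.

\begin{corollary}\label{cor}
If $\gamma_1>0$ or if $V$ is even, the energy fluctuation field converges to the stationary solution of \eqref{spde}, with $\chi=\|\bar\E\|^2$ and $D_e=\kappa/(\beta^2\chi)$.
\end{corollary}

\begin{remark}
Conditions (V1)--(V3) hold whenever $V$ is smooth and $0<\delta_-\le V''\le\delta_+$. Thus the case $\gamma_2=\gamma_3=0$ of Corollary \ref{cor} gives the main theorem of \cite{OS}, here in the periodic Sobolev norm, with no symmetry and no restriction on $\delta_-/\delta_+$.
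\end{remark}

\begin{remark}
When $\gamma_1=0$, replacing $V(r)$ by $V(r)-\tau r$ does not change the dynamics. The theorems therefore cover the Gibbs state of any tension $\tau$ for which the new potential satisfies (V2).
\end{remark}

\section{Strategy of the proof of the main theorem}\label{sec:strategy}

We work with one Fourier mode at a time. For $n\in\Z$ put
\[
q=2\pi n,\qquad\theta=q/N,\qquad\delta_N=e^{\ii\theta}-1,
\]
so that $N|\delta_N|\le|q|$ and $N\delta_N\to\ii q$. A function $f$ on $\Omega_N$ has \emph{wave number} $\theta$ if $\tau_1f=e^{-\ii\theta}f$, the shift being cyclic. An example, for local $w$ and large $N$, is
\[
[w]=\sum_{x\in\T_N}e^{\ii\theta x}\tau_xw .
\]
If $f$ has wave number $\theta$, then
\begin{equation}\label{wave}
\begin{gathered}
\la f,\tau_xw\ra=e^{\ii\theta x}\la f,w\ra,\qquad\la f,[w]\ra=N\la f,w\ra,\\
\nabla_xf=e^{\ii\theta x}\tau_x\nabla_0f,\qquad\D_N(f)=N\|\nabla_0f\|^2 .
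\end{gathered}
\end{equation}
By \eqref{conserve}, for $h\in\mathfrak E$,
\begin{equation}\label{hmode}
\nabla_0[h]=\delta_N\nabla_0h_1,\qquad A_N[h]=\delta_N[W^h].
\end{equation}
The modes of the fluctuation field are $y_N(\omega_t)$, where $y_N=N^{-1/2}[h]$.

Theorem \ref{thm:main} is a consequence of the next two lemmas. In Section \ref{sec:hilbert} we construct real vectors $\xi_h\in L^2(\nu)^4$, linear in $h$, such that
\begin{equation}\label{xi}
\la\xi_h,\xi_{h'}\ra=\la Dh,h'\ra,\qquad
\xi_h\in\overline{\{\nabla_0(h_1+\Gamma_F):F\in\Cy\text{ real}\}} .
\end{equation}

\begin{lemma}\label{lem:res}
Let $n\neq0$ and let $h\in\mathfrak E$ satisfy $Dh=D_hh$. There are $u_N\in C_c^\infty(\Omega_N)$ of wave number $\theta$ such that, with $\hat u_N=N^{-1/2}\delta_Nu_N$,
\[
\|\hat u_N-y_N\|\to0,\quad\|N^2L_N\hat u_N+q^2D_hy_N\|\to0,\quad\|\nabla_0u_N-\xi_h\|\to0 .
\]
\end{lemma}

\begin{lemma}\label{lem:tight}
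For $h\in\mathfrak E$ and $n\in\Z$, the processes $y_N(\omega_t)$ are tight in $C([0,T],\mathbb C)$. Moreover $\mathbb E\sup_{t\le T}|y_N(\omega_t)|^2\le C(1+n^2)$, with $C$ independent of $n$ and $N$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $y_N^{a,n}$ for the mode $n$ of $h^a$. Since $k>3/2$, Lemma \ref{lem:tight} shows that the modes $|n|>m$ contribute little to the norm of $C([0,T],\mathfrak H_{-k})$ when $m$ is large, uniformly in $N$. It is therefore enough to identify the limit points $(y^{a,n})$ of a finite family of modes. By the central limit theorem their initial values are jointly Gaussian, with $\mathbb E[y_0^{a,n}\overline{y_0^{b,n'}}]=\mathbf 1_{a=b,\,n=n'}$. The modes $n=0$ are constant in time. We show that for $n\ne0$ the processes
\begin{equation}\label{OU}
B_t^{a,n}=y_t^{a,n}-y_0^{a,n}+q^2D_a\int_0^ty_s^{a,n}\,ds
\end{equation}
form a Brownian motion independent of the initial values, with
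\[
\mathbb E\big[B_t^{a,n}\overline{B_t^{b,n'}}\big]=2q^2D_at\,\mathbf 1_{a=b,\,n=n'}.
\]
As $y^{a,-n}=\overline{y^{a,n}}$, this determines the limit, and it is the one in the theorem.

Let $M_t^f=f(\omega_t)-f(\omega_0)-\int_0^tN^2L_Nf(\omega_s)ds$ be the Dynkin martingale of $f$. The predictable bracket of $M^f$ and $\overline{M^g}$ is
\begin{equation}\label{bracket}
2N^2\int_0^t\sum_{x\in\T_N}\big(\nabla_xf\cdot\overline{\nabla_xg}\big)(\omega_s)\,ds .
\end{equation}
Given $\epsilon>0$, choose by \eqref{xi} real $F^a\in\Cy$ such that $\eta^a=\nabla_0(h^a_1+\Gamma_{F^a})$ is within $\epsilon$ of $\xi_{h^a}$. Let $M^{a,n}$ be the Dynkin martingale of $N^{-1/2}([h^a]+\delta_N[F^a])$, and let $\eta_N^{a,n}=\nabla_0(h_1^a+[F^a])$. The vectors $\eta_N^{a,n}$ depend on a fixed finite set of sites and converge to $\eta^a$.

By Lemma \ref{lem:res} and stationarity, the expression \eqref{OU} formed with $y_N^{a,n}(\omega_t)$ differs from $M_t^{\hat u_N}$ by a term that vanishes in $L^2$. By \eqref{wave}, \eqref{hmode} and \eqref{bracket},
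\[
\lim_N\mathbb E|M_t^{\hat u_N}-M_t^{a,n}|^2
=\lim_N2tN^2|\delta_N|^2\|\nabla_0u_N-\eta_N^{a,n}\|^2\le2tq^2\epsilon^2 .
\]
The jumps of $M^{a,n}$ are $O(N^{-3/2})$. With primes referring to the mode $n'$, the bracket of $M^{a,n}$ and $\overline{M^{b,n'}}$ is
\[
2N^2\delta_N\overline{\delta_N'}\int_0^t\frac1N\sum_{x\in\T_N}e^{\ii(\theta-\theta')x}\,\tau_x\big(\eta_N^{a,n}\cdot\overline{\eta_N^{b,n'}}\big)(\omega_s)\,ds .
\]
By the law of large numbers under $\nu$ it converges in $L^1$ to $2q^2t\la\eta^a,\eta^b\ra\mathbf 1_{n=n'}$.

Martingales with uniformly vanishing jumps, whose continuous brackets converge in probability to a deterministic linear function of time, converge to the corresponding Brownian motion \cite[Theorem 7.1.4]{EK}. This applies to $(M^{a,n})$. It still applies after conditioning on events that depend on $\omega_0$ and have probability bounded below, so the limit is independent of the initial values. Letting $\epsilon\to0$ and using \eqref{xi} gives the finite dimensional distributions of \eqref{OU}.
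\end{proof}

\section{Hilbert space}\label{sec:hilbert}

Functions may be complex valued, and maps that are linear in $h$ are extended complex linearly. Constants $C$ never depend on $N$.

\subsection{Sobolev spaces}
For a coordinate $a\in\{r_x,p_x\}$ let $V_a$ be its energy, that is $V(r_x)$ or $p_x^2/2$. The adjoint of $\partial_a$ is $\partial_a^*=-\partial_a+\beta V_a'$, and $[\partial_a,\partial_a^*]=\beta V_a''$. The fields $X_x,Y_x,R_x$ are all of the form
\begin{equation}\label{Zab}
Z_{a,b}=V_b'\partial_a-V_a'\partial_b=\beta^{-1}(\partial_b^*\partial_a-\partial_a^*\partial_b),\qquad a\neq b.
\end{equation}

Let $\cL_a=\partial_a^*\partial_a$. We use two standard facts on this one-dimensional operator \cite[Sections 3.2 and 4.5]{BGL}. It is essentially self-adjoint on $C_c^\infty(\R)$. By (V2) and Muckenhoupt's criterion, it satisfies a Poincar\'e inequality. The $\cL_a$ act on different variables, so they commute, and there is $c>0$ such that for every finite set $I$ of coordinates
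\begin{equation}\label{poinc}
\sum_{a\in I}\cL_a\ge c\quad\text{on centered functions of the coordinates in }I .
\end{equation}

For finite $\Lambda\subset\Z$ let $\HH^2(\Lambda)$ and $\HH^1(\Lambda)$ be the domain and the form domain of $\sum_{x\in\Lambda}(\cL_{r_x}+\cL_{p_x})$ on functions of the sites in $\Lambda$. Let $\HH^2$ and $\HH^1$ be their unions over $\Lambda$. The space $C_c^\infty(\R^{2\Lambda})$ is dense in $\HH^2(\Lambda)$. A smooth local function whose derivatives up to order $i\in\{1,2\}$ grow polynomially is in $\HH^i$. In particular $\mathfrak E\subset\HH^2$, while $W^h$, $AF$ and $\nabla_0^*\psi$ are centered elements of $\HH^1$ for $F\in\Cy$ and $\psi\in\Cy^4$.

For $a\neq b$ we have
\[
\|\partial_b^*\partial_aF\|^2=\la\cL_aF,\cL_bF\ra+\beta\la V_b''\partial_aF,\partial_aF\ra .
\]
Since $V''$ is bounded, \eqref{Zab} gives
\begin{equation}\label{ZH2}
\|Z_{a,b}F\|^2\le C\big(\|\cL_aF\|+\|\cL_bF\|\big)\big(\|F\|+\|\cL_aF\|+\|\cL_bF\|\big).
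\end{equation}
Thus all our vector fields are continuous from $\HH^2(\Lambda)$ to $L^2(\nu)$.

\subsection{Odd functions}
Put $\F_N(f)=\sum_{x\in\T_N}\|\pi_xf\|^2$.

\begin{lemma}\label{lem:odd}
For $f\in\HH^2$ we have $\|\pi_xf\|\le C\|\nabla_xf\|$. If $f\in\HH^2(\Lambda_N)$ is odd, then $\|f\|^2\le\F_N(f)\le C\D_N(f)$.
\end{lemma}

\begin{proof}
The first bound is trivial if $\gamma_3>0$. Otherwise take $Z=R_x$ if $\gamma_2>0$, and $Z=X_x$ if $\gamma_2=0$. The orbits of $R_x$ have period $2\pi$. Along an orbit of $X_x$ the function $z=r_x-r_*$ solves $\ddot z+k(t)z=0$ with $k\ge\delta$, by (V3). By Sturm's comparison theorem the period is at most $2\pi/\sqrt\delta$.

In both cases $\nu$ induces the time-uniform measure on each orbit, and $\sigma_x$ preserves the orbit and this measure. So $\pi_xf$ has mean zero on each orbit, and Wirtinger's inequality gives $\|\pi_xf\|\le C\|Z\pi_xf\|$. As $Z\pi_x=(1-\pi_x)Z$, the first bound follows.

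For the second, decompose $f$ according to its parity in each velocity. Every component is odd in at least one of them.
\end{proof}

Applying the lemma to $\sum_{x\in\T_N}\tau_xG$ with $N$ large gives $\lla G,G\rra\le C\|\nabla_0\Gamma_G\|^2$ for odd $G\in\Cy$. By the Schwarz inequality for $\lla\cdot,\cdot\rra$, an odd function $g$ of the sites in an interval $\Lambda$ satisfies
\begin{equation}\label{H-1}
\tri g\tri_{-1}\le C\lla g,g\rra^{1/2}\le C|\Lambda|^{1/2}\|g\| .
\end{equation}

\subsection{The vectors $\xi_h$}
Let $\K=L^2(\nu)^4$. We have $\nabla_0\Theta=\hat\Theta\nabla_0$, where
\[
\hat\Theta(\psi^1,\psi^2,\psi^3,\psi^4)=(-\Theta\psi^1,-\Theta\psi^2,\Theta\psi^3,\Theta\psi^4).
\]
So gradients of even and of odd functions lie in the two orthogonal eigenspaces $\K_+$ and $\K_-$ of $\hat\Theta$. Let $\K^o\subset\K_-$ be the closure of $\{\nabla_0\Gamma_G:G\in\Cy\text{ odd}\}$. By \eqref{H-1}, for each odd local $g\in L^2(\nu)$ there is a unique $\B g\in\K^o$ such that
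\begin{equation}\label{Bdef}
\la\B g,\nabla_0\Gamma_G\ra=\lla g,G\rra\quad\text{for odd }G\in\Cy,\qquad\text{and}\qquad\|\B g\|=\tri g\tri_{-1}.
\end{equation}
For even $F\in\Cy$ and for $h\in\mathfrak E$ set
\[
\mathcal TF=\nabla_0\Gamma_F+\B AF,\qquad\zeta_h=\nabla_0h_1+\B W^h,
\]
and let $\mathcal G$ be the closure of the range of $\mathcal T$. By \eqref{ZH2}, \eqref{H-1} and density, we have $\mathcal TF\in\mathcal G$ for every even $F\in\HH^2$. Likewise $\nabla_0\Gamma_G\in\K^o$, and \eqref{Bdef} holds, for every odd $G\in\HH^2$.

Define $\xi_h$ as the orthogonal projection of $\zeta_h$ on $\mathcal G^\perp$. Since $\K_+\perp\K_-$, formula \eqref{K} reads
\[
K(h)=\inf_F\|\zeta_h+\mathcal TF\|^2=\|\xi_h\|^2 .
\]
So $K$ is a finite nonnegative quadratic form, and the first part of \eqref{xi} holds. The second part holds because $\B$ takes values in $\K^o$ and all operators are real.

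\section{The resolvent equation}\label{sec:res}

In this section we prove Lemma \ref{lem:res}. We use two propositions, proved in Sections \ref{sec:cons} and \ref{sec:closed}. The first says that there are no hidden conserved quantities.

\begin{proposition}\label{prop:cons}
Let $\varphi$ be a real linear functional on the real local functions of $L^2(\nu)$, with $\varphi(1)=0$ and $\varphi\circ\tau_1=\varphi$. Assume that:
\begin{enumerate}[(a)]
\item $|\varphi(w)|\le C|\Lambda|^{1/2}\|w\|$ if $w$ depends on the sites of an interval $\Lambda$;
\item $\varphi(\pi_xw)=\varphi(Aw)=\gamma_1\varphi(X_xw)=0$ for all $w\in\Cy$ and $x\in\Z$.
\end{enumerate}
Then $\varphi=\lla k,\cdot\rra$ for some $k\in\mathfrak E$.
\end{proposition}

The second replaces the characterization of closed forms.

\begin{proposition}\label{prop:loc}
Fix $n\ne0$. For $N$ in an infinite set, let $v_N\in\HH^2(\Lambda_N)$ have wave number $\theta$ and be all even or all odd. Assume that
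\[
\|v_N\|^2\le CN^3,\qquad\|\nabla_0v_N\|\le C,\qquad N^{-1}\la v_N,w\ra\to0
\]
for every centered local $w\in L^2(\nu)$. Then there are $F_N\in\HH^2(\Lambda_N)$, of the same parity as $v_N$, with the following properties.
\begin{enumerate}[(a)]
\item $\|\nabla_0\Gamma_{F_N}\|$ is bounded.
\item $\lla F_N,w\rra-\la v_N,w\ra\to0$ for every centered $w\in\HH^1$.
\item If $v_N$ is even and $|\la A_Nv_N,\phi\ra|^2\le CN\D_N(\phi)$ for all odd $\phi\in\HH^2(\Lambda_N)$, then $\tri AF_N\tri_{-1}$ is bounded.
\end{enumerate}
\end{proposition}

Take $w=\nabla_0^*\psi$ with $\psi\in\Cy^4$ in (b), and use (a). We obtain
\begin{equation}\label{samelimit}
\nabla_0\Gamma_{F_N}-\nabla_0v_N\rightharpoonup0\quad\text{weakly in }\K .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:res}]
Let $\alpha=1+q^2D_h$. Since $C_c^\infty(\Omega_N)$ is a core, we can choose $u_N$ in it with
\begin{equation}\label{reseq}
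u_N-N^2L_Nu_N=\alpha\delta_N^{-1}[h]+e_N,\qquad\|e_N\|\le1 .
\end{equation}
After applying the orthogonal projection $N^{-1}\sum_xe^{\ii\theta x}\tau_x$, which commutes with $L_N$, we may assume that $u_N$ has wave number $\theta$. It suffices to show that every subsequence has a further subsequence along which the conclusions hold.

\medskip\noindent\textbf{Step 1. A priori bounds.}
Testing \eqref{reseq} with $u_N$ gives
\begin{equation}\label{energy}
\|u_N\|^2+N^3\|\nabla_0u_N\|^2=\operatorname{Re}\la\alpha\delta_N^{-1}[h]+e_N,u_N\ra .
\end{equation}
As $\|[h]\|^2=N\|h\|^2$, it follows that
\begin{equation}\label{apriori}
\|u_N\|^2\le CN^3,\qquad\|\nabla_0u_N\|\le C,\qquad\|L_Nu_N\|\le CN^{-1/2}.
\end{equation}
Let $f_N$ and $g_N$ be the even and odd parts of $u_N$. Both have wave number $\theta$ and satisfy the first two bounds. Lemma \ref{lem:odd} gives $\|g_N\|^2\le CN$. Since $\Theta$ commutes with $S_N$ and anticommutes with $A_N$, the even and odd parts of $L_Nu_N$ satisfy
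\begin{equation}\label{split}
\|S_Nf_N+A_Ng_N\|+\|A_Nf_N+S_Ng_N\|\le CN^{-1/2}.
\end{equation}
Hence, for odd $\phi\in\HH^2(\Lambda_N)$,
\begin{equation}\label{Af}
|\la A_Nf_N,\phi\ra|\le|\D_N(g_N,\phi)|+CN^{-1/2}\|\phi\|\le C\big(N\D_N(\phi)\big)^{1/2}.
\end{equation}
Along a subsequence, $\nabla_0f_N\rightharpoonup\xi^+\in\K_+$ and $\nabla_0g_N\rightharpoonup\xi^-\in\K_-$. Put $\xi=\xi^++\xi^-$. By \eqref{wave}, for $F\in\Cy$,
\begin{equation}\label{Dlim}
\D_N(f_N,F)\to\la\xi^+,\nabla_0\Gamma_F\ra,\qquad\D_N(g_N,F)\to\la\xi^-,\nabla_0\Gamma_F\ra .
\end{equation}

\medskip\noindent\textbf{Step 2. The leading order.}
For large $N$ we have $\la u_N\ra=0$. If $w$ is centered and depends on an interval $\Lambda$, then $\|[w]\|^2\le2N|\Lambda|\|w\|^2$. So \eqref{wave} and \eqref{apriori} give $|\delta_N\la u_N,w\ra|\le C|\Lambda|^{1/2}\|w\|$. By weak compactness and a diagonal argument, we may assume that
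\[
\varphi(w)=\lim_N\delta_N\la u_N,w\ra
\]
exists for every local $w\in L^2(\nu)$. By \eqref{wave}, $\varphi$ is translation invariant.

For $w\in\Cy$, the quantities $\la u_N,\pi_xw\ra$, $\gamma_1\la u_N,X_xw\ra$ and
\[
\la u_N,Aw\ra=-\D_N(u_N,w)-\la L_Nu_N,w\ra
\]
are bounded, by Lemma \ref{lem:odd} and \eqref{apriori}. So Proposition \ref{prop:cons} applies to the real and imaginary parts of $\varphi$. We get $\varphi=\lla k,\cdot\rra$ with $k$ in the complexification of $\mathfrak E$.

\medskip\noindent\textbf{Step 3. The odd part.}
Since $\|g_N\|^2\le CN$, Proposition \ref{prop:loc} applies to $g_N$. It gives odd $G_N\in\HH^2$ with $\nabla_0\Gamma_{G_N}\rightharpoonup\xi^-$. Thus $\xi^-\in\K^o$. Moreover, by (b) and \eqref{Bdef}, for odd $w\in\HH^1$,
\begin{equation}\label{glim}
\lim_N\la g_N,w\ra=\lim_N\la\nabla_0\Gamma_{G_N},\B w\ra=\la\xi^-,\B w\ra .
\end{equation}

\medskip\noindent\textbf{Step 4. The even part.}
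Let $v_N=f_N-\delta_N^{-1}[k]$. By Step 2, $N^{-1}\la v_N,w\ra\to0$ for every centered local $w$. By \eqref{hmode},
\[
\nabla_0v_N=\nabla_0f_N-\nabla_0k_1,\qquad A_Nv_N=A_Nf_N-[W^k].
\]
All the hypotheses of Proposition \ref{prop:loc} hold. For the one in (c), use \eqref{Af}, the bound $\|[W^k]\|^2\le CN$ and Lemma \ref{lem:odd}. Let $F_N$ be the resulting even functions. By \eqref{samelimit}, $\nabla_0\Gamma_{F_N}\rightharpoonup\xi^+-\nabla_0k_1$.

For odd $G\in\Cy$, we use (b), \eqref{split} and \eqref{Dlim} to get
\begin{align*}
\la\B AF_N,\nabla_0\Gamma_G\ra&=-\lla F_N,AG\rra=\la A_Nv_N,G\ra+o(1)\\
&=\D_N(g_N,G)-\la[W^k],G\ra+o(1)\ \longrightarrow\ \la\xi^--\B W^k,\nabla_0\Gamma_G\ra .
\end{align*}
By (c) the vectors $\B AF_N$ are bounded in $\K^o$, and $\xi^--\B W^k\in\K^o$ by Step 3. Hence $\B AF_N\rightharpoonup\xi^--\B W^k$. So $\mathcal TF_N\rightharpoonup\xi-\zeta_k$, and $\xi-\zeta_k\in\mathcal G$.

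On the other hand, for even $F\in\Cy$, \eqref{split} gives $\D_N(f_N,F)+\la g_N,AF\ra\to0$. By \eqref{Dlim} and \eqref{glim} this says $\la\xi,\mathcal TF\ra=0$. Thus $\xi\in\mathcal G^\perp$, and therefore $\xi=\xi_k$.

\medskip\noindent\textbf{Step 5. Identification of $k$.}
For $h'\in\mathfrak E$, by \eqref{wave} and \eqref{hmode},
\[
\la-L_Nu_N,[h']\ra=N\bar\delta_N\big\{\la\nabla_0f_N,\nabla_0h_1'\ra+\la g_N,W^{h'}\ra\big\}.
\]
By \eqref{glim}, the expression in braces converges to $\la\xi_k,\zeta_{h'}\ra=\la Dk,h'\ra$. Test \eqref{reseq} with $[h']$ and multiply by $\delta_N/N$. In the limit,
\[
\la k,h'\ra+q^2\la Dk,h'\ra=\alpha\la h,h'\ra .
\]
Since $1+q^2D$ is invertible, $k=h$.

\medskip\noindent\textbf{Step 6. Strong convergence.}
We now know that $\la\hat u_N,y_N\ra=\delta_N\la u_N,h\ra\to\|h\|^2$ and that $\nabla_0u_N\rightharpoonup\xi_h$. Multiplying \eqref{energy} by $|\delta_N|^2/N$ gives
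\[
\|\hat u_N\|^2+N^2|\delta_N|^2\|\nabla_0u_N\|^2\to\alpha\|h\|^2=\|h\|^2+q^2\|\xi_h\|^2 .
\]
Expanding the squares, and using $\|y_N\|=\|h\|$, we obtain
\[
\|\hat u_N-y_N\|^2+q^2\|\nabla_0u_N-\xi_h\|^2\to0 .
\]
Finally, by \eqref{reseq}, $N^2L_N\hat u_N+q^2D_hy_N=\hat u_N-y_N-N^{-1/2}\delta_Ne_N\to0$.
\end{proof}

\section{Tightness}\label{sec:tight}

\begin{proof}[Proof of Lemma \ref{lem:tight}]
Flips do not change $y_N$, so $y_N(\omega_t)$ is continuous. Let $M$ and $\hat M$ be the Dynkin martingales of $y_N$ for the process $\omega_t$ and for the reversed process $\omega_{T-t}$. Subtracting the two Dynkin formulas and using \eqref{hmode} gives
\begin{equation}\label{fb}
y_N(\omega_t)-y_N(\omega_0)=\tfrac12M_t-\tfrac12(\hat M_T-\hat M_{T-t})+N\delta_N\,I_t(W^h),
\end{equation}
where $I_t(g)=\int_0^t\sqrt N\,[g](\omega_s)\,ds$.

Both martingales are continuous. Their brackets grow at the rate $2N|\delta_N|^2\sum_x\tau_x|\nabla_0h_1|^2$, whose $L^2$ norm is at most $Cq^2$. By the Burkholder--Davis--Gundy inequality,
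\[
\mathbb E\sup_{t\le T}|M_t|^2\le Cq^2,\qquad\mathbb E|M_t-M_s|^4\le Cq^4|t-s|^2,
\]
and the same holds for $\hat M$. So the martingale terms are tight.

For the last term we use two general bounds for a stationary Markov process whose generator and its adjoint have a common core. For real $U$, with suprema over real $f$ in the core,
\begin{align}
\mathbb E\sup_{t\le T}\Big(\int_0^tU(\omega_s)ds\Big)^2&\le24\,T\sup_f\big\{2\la U,f\ra-N^2\D_N(f)\big\},\label{KV}\\
\log\mathbb E\exp\int_0^tU(\omega_s)ds&\le t\sup_{\|f\|=1}\big\{\la U,f^2\ra-N^2\D_N(f)\big\}.\label{FK}
\end{align}
The first is \cite[Lemma 2.4]{KLO}. The second, for bounded $U$, follows by differentiating the $L^2$ norm along the Feynman--Kac semigroup.

Let $g$ be a real function of the sites $0,1$ that is odd in $p_0$. By Lemma \ref{lem:odd},
\[
|\la\sqrt N[g],f\ra|\le\sqrt N\,\|g\|\sum_x\|\pi_xf\|\le C\|g\|\big(N^2\D_N(f)\big)^{1/2}.
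\]
So \eqref{KV} gives
\begin{equation}\label{Isup}
\mathbb E\sup_{t\le T}|I_t(g)|^2\le C\|g\|^2 .
\end{equation}
With $g=W^h$ in \eqref{fb}, this proves the moment bound of the lemma.

If $g$ is also bounded, then $|\la\tau_xg,f^2\ra|\le2\|g\|_\infty\|f\|\|\pi_xf\|$ for real $f$. So \eqref{FK} gives $\log\mathbb E\exp\{a\operatorname{Re}I_t(g)\}\le Ca^2\|g\|_\infty^2t$ for all real $a$, and similarly for the imaginary part. By stationarity $\mathbb E|I_t(g)-I_s(g)|^4\le C\|g\|_\infty^4|t-s|^2$, so $I(g)$ is tight.

Apply this to $g=W^h\mathbf 1_{|W^h|\le b}$. By \eqref{Isup}, the remainder $I(W^h-g)$ tends to zero in the supremum norm as $b\to\infty$, uniformly in $N$. Hence $I(W^h)$ is tight.
\end{proof}

\section{Commutator estimates}\label{sec:comm}

For a coordinate $a$ at site $x\in\Lambda_N$ put $\lambda_a=e^{|x|}$. For $1\le\ell\le N/8$ define, on functions of the sites in $\Lambda_N$,
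\[
\M=\sum_a\lambda_a\cL_a,\qquad J_s=(1+e^{-s}\M)^{-1},\qquad\Phi=\frac1\ell\int_\ell^{2\ell}J_s\,ds .
\]
The operator $\M$ is self-adjoint with domain $\HH^2(\Lambda_N)$. The operator $\Phi$ is a self-adjoint contraction that commutes with every $\sigma_x$, and $\|\M\Phi f\|\le e^{2\ell}\|f\|$. Roughly, $J_s$ averages out the sites with $|x|>s$ and leaves smooth functions of the other sites almost unchanged.

Let $\mathcal Z$ be the family of the fields $X_x,Y_x,R_x$, $x\in\T_N$. The following lemma is the key estimate of the paper.

\begin{lemma}\label{lem:comm}
For $Z\in\mathcal Z$ the commutator $C_Z=Z\Phi-\Phi Z$, defined on $\HH^2(\Lambda_N)$, extends to a bounded symmetric operator. With $C$ independent of $N$ and $\ell$,
\begin{equation}\label{comm1}
\sum_{Z\in\mathcal Z}\|C_Zf\|^2\le\frac C{\ell^2}\|f\|^2 ,
\end{equation}
\begin{equation}\label{comm2}
|\la(A_N\Phi-\Phi A_N)f,g\ra|\le\frac C\ell\Big(\|f\|\,\F_N(g)^{1/2}+\|g\|\,\F_N(f)^{1/2}\Big).
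\end{equation}
\end{lemma}

\begin{proof}
Let $Z=Z_{a,b}\in\mathcal Z$. We have $[\cL_a,\partial_a]=-\beta V_a''\partial_a$ and $[\cL_a,\partial_a^*]=\beta\partial_a^*V_a''$. With \eqref{Zab} this gives
\[
\M Z-Z\M=\partial_b^*\,c_Z\,\partial_a+\partial_a^*\,c_Z\,\partial_b,\qquad c_Z=\lambda_bV_b''-\lambda_aV_a'' .
\]
Therefore
\begin{equation}\label{BZ}
\la Zf,\M g\ra+\la\M f,Zg\ra=\la c_Z\partial_af,\partial_bg\ra+\la c_Z\partial_bf,\partial_ag\ra=:B_Z(f,g).
\end{equation}
This holds first for $f,g\in C_c^\infty(\Omega_N)$, and then on $\HH^2(\Lambda_N)$ by \eqref{ZH2}. The weights of neighbouring sites of $\T_N$ differ by a factor at most $e$, also across the two ends of $\Lambda_N$. As $V''$ is bounded,
\begin{equation}\label{cZ}
|c_Z|\le C(\lambda_a\lambda_b)^{1/2}.
\end{equation}

Let $f\in\HH^2(\Lambda_N)$. Write $f=J_sf+e^{-s}\M J_sf$, and the same for $g$. By the antisymmetry of $Z$ and \eqref{BZ},
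\[
\la(ZJ_s-J_sZ)f,g\ra=\la ZJ_sf,g\ra+\la f,ZJ_sg\ra=e^{-s}B_Z(J_sf,J_sg).
\]
The form $B_Z$ is Hermitian, so $C_Z$ is symmetric. Define
\[
Q_Z(f)=\int_\R e^{-s}\big(\lambda_a\|\partial_aJ_sf\|^2+\lambda_b\|\partial_bJ_sf\|^2\big)ds .
\]
By \eqref{cZ} and the Schwarz inequality, $|\la C_Zf,g\ra|\le C\ell^{-1}Q_Z(f)^{1/2}Q_Z(g)^{1/2}$.

For every $\mu>0$ we have $\int_\R e^{-s}\mu\,(1+e^{-s}\mu)^{-2}ds=1$. Each coordinate occurs in at most four fields of $\mathcal Z$. So, by the spectral theorem,
\[
\sum_{Z\in\mathcal Z}Q_Z(f)\le4\int_\R e^{-s}\la\M J_sf,J_sf\ra\,ds\le4\|f\|^2 .
\]
In particular $Q_Z(g)\le4\|g\|^2$, whence $\|C_Zf\|^2\le C\ell^{-2}Q_Z(f)$. Summing over $Z$ proves \eqref{comm1}.

If $Z$ is $X_x$ or $Y_x$, it anticommutes with $\sigma_x$, and so does $C_Z$. This means that $C_Z=\pi_xC_Z+C_Z\pi_x$. Hence
\[
|\la C_Zf,g\ra|\le\|C_Zf\|\,\|\pi_xg\|+\|\pi_xf\|\,\|C_Zg\| .
\]
Summing over these $2N$ fields and using \eqref{comm1} gives \eqref{comm2}.
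\end{proof}

Next we regard $\Phi f$ as a local function on $\Omega$, and show that the ends of $\Lambda_N$ play no role. Let $\D_N^\circ(f)$ be the sum of $\|\nabla_xf\|^2$ over the $x\in\Z$ with $x,x+1\in\Lambda_N$.

\begin{lemma}\label{lem:edge}
For $f\in\HH^2(\Lambda_N)$,
\begin{gather}
\D_N(\Phi f)+\sum_{x\in\Z}\|\nabla_x\Phi f\|^2\le C\big(\D_N^\circ(f)+\ell^{-2}\|f\|^2\big),\label{DPhi}\\
\|(A-A_N)\Phi f\|\le Ce^{-N/8}\|f\| .\label{AAN}
\end{gather}
\end{lemma}

\begin{proof}
Let $a$ be a coordinate at a site with $|x|\ge N/2-1$. If the site is not in $\Lambda_N$, then $\cL_a\Phi f=0$. Otherwise, as the operators $\cL_b$ are nonnegative and commute,
\[
\|\cL_a\Phi f\|\le\lambda_a^{-1}\|\M\Phi f\|\le Ce^{-N/4}\|f\| .
\]
By \eqref{ZH2}, $\|Z_{a,b}\Phi f\|\le Ce^{-N/8}\|f\|$ for any two such coordinates. By the Poincar\'e inequality in $p_x$, the same bound holds for $\pi_x\Phi f$ at such a site. This covers the bond of $\T_N$ that joins the two ends of $\Lambda_N$ and the two bonds of $\Z$ that leave $\Lambda_N$. In particular it gives \eqref{AAN}.

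On the interior bonds, use $Z\Phi f=\Phi Zf+C_Zf$, $\pi_x\Phi f=\Phi\pi_xf$ and \eqref{comm1}. This gives \eqref{DPhi}.
\end{proof}

\section{Closed forms}\label{sec:closed}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Take $\ell=N/(8|q|)$ with $N$ large, and put
\[
\rho(x)=\frac1\ell\int_\ell^{2\ell}\mathbf 1_{s>|x|}\,ds,\qquad\mu_N=\sum_{x\in\Z}\rho(x)e^{\ii\theta x},\qquad F_N=\mu_N^{-1}\Phi v_N .
\]
The function $\rho$ is even, equals $1$ on $[-\ell,\ell]$, and vanishes where $|\theta x|\ge1/4$. So $\mu_N$ is real and $\mu_N\ge\ell$. The function $F_N$ is in $\HH^2(\Lambda_N)$ and has the parity of $v_N$. Recall that $\D_N(v_N)=N\|\nabla_0v_N\|^2\le CN$.

\medskip\noindent\textbf{Proof of (a).}
The sum $\nabla_0\Gamma_{F_N}=\sum_x\tau_{-x}\nabla_xF_N$ has at most $N+1$ nonzero terms. By \eqref{DPhi},
\[
\|\nabla_0\Gamma_{F_N}\|^2\le\frac{C(N+1)}{\mu_N^2}\big(\D_N(v_N)+\ell^{-2}\|v_N\|^2\big)\le C .
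\]

\medskip\noindent\textbf{Proof of (b).}
Let $w\in\HH^1$ be centered and depend on the sites in $[-m,m]$. For $t\in\R$ set
\[
\M^\pm=\sum_{|y|\le m}e^{\pm y}(\cL_{r_y}+\cL_{p_y}),\qquad
w_t^\pm=(1+e^{-t}\M^\pm)^{-1}w-\mathbf 1_{t>0}\,w .
\]
The $w_t^\pm$ are centered local functions that do not depend on $N$, and
\begin{equation}\label{wt}
\|w_t^\pm\|\le Ce^{-|t|/2}.
\end{equation}
For $t>0$ this follows from $z/(1+z)\le\sqrt z$ and $w\in\HH^1$. For $t\le0$ it follows from \eqref{poinc}.

We have $\lla\Phi v_N,w\rra=\sum_{x\in\Z}\la\Phi v_N,\tau_xw\ra$. We compare the term of index $x$ with $\rho(x)e^{\ii\theta x}\la v_N,w\ra$, in three cases.

If $|x|<m$, then $\rho(x)=1$ and $\|\Phi\tau_xw-\tau_xw\|\le Ce^{-\ell/2}$, as in \eqref{wt}. Since $\|v_N\|\le CN^{3/2}$, the difference is $o(1)$.

If $[x-m,x+m]$ is not contained in $\Lambda_N$, then $\rho(x)=0$. The term vanishes unless this interval meets $\Lambda_N$, which happens for at most $4m$ values of $x$. For those we replace $\tau_xw$ by its conditional expectation $w'$ given the sites in $\Lambda_N$. It is a centered function of sites at distance at least $N/2-2m-1$ from the origin. By \eqref{poinc}, $\|\Phi w'\|\le Ce^{2\ell-N/2}$, and the difference is again $o(1)$.

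For every other $x$, let $\pm$ be the sign of $x$. On functions of the sites in $[x-m,x+m]$, the operator $\M$ acts as $e^{|x|}\tau_x\M^\pm\tau_{-x}$. Therefore
\[
J_s\tau_xw=\tau_x\big(\mathbf 1_{s>|x|}\,w+w^\pm_{s-|x|}\big).
\]
By \eqref{wave}, the difference equals $e^{\ii\theta x}\ell^{-1}\int_\ell^{2\ell}\la v_N,w^\pm_{s-|x|}\ra\,ds$.

For given $t$ and a given sign, at most $\ell+1$ values of $x$ satisfy $t+|x|\in[\ell,2\ell]$. Summing over $x$ and dividing by $\mu_N$, we get
\[
\big|\lla F_N,w\rra-\la v_N,w\ra\big|\le C\sum_\pm\int_\R\frac{|\la v_N,w_t^\pm\ra|}N\,dt+o(1).
\]
The integrand tends to zero for each $t$, by hypothesis. By \eqref{wave} it is at most $N^{-2}\|v_N\|\,\|[w_t^\pm]\|\le C\|w_t^\pm\|$. So (b) follows from \eqref{wt} and dominated convergence.

\medskip\noindent\textbf{Proof of (c).}
By \eqref{AAN} and \eqref{H-1}, $\tri(A-A_N)F_N\tri_{-1}\to0$. It remains to bound $\lla A_NF_N,G\rra$ for odd $G\in\Cy$ with $\|\nabla_0\Gamma_G\|\le1$.

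Let $\phi$ be the sum over $x\in\Z$ of the conditional expectations of $\tau_xG$ given the sites in $\Lambda_N$. This is a finite sum, and $\phi$ is an odd element of $\HH^2(\Lambda_N)$. The conditional expectation commutes with $\pi_x$ for $x\in\Lambda_N$, and with $\nabla_x$ for $x,x+1\in\Lambda_N$. By Jensen's inequality and Lemma \ref{lem:odd},
\[
\D_N^\circ(\phi)\le N,\qquad\|\phi\|^2\le\F_N(\phi)\le CN .
\]
Then \eqref{DPhi} gives $\D_N(\Phi\phi)\le CN$. Now
\[
\mu_N\lla A_NF_N,G\rra=\la A_N\Phi v_N,\phi\ra=\la A_Nv_N,\Phi\phi\ra+\la(A_N\Phi-\Phi A_N)v_N,\phi\ra .
\]
Since $\Phi\phi$ is odd, the hypothesis of (c) bounds the first term by $CN$. By \eqref{comm2} and $\F_N(v_N)\le C\D_N(v_N)\le CN$, the second term is at most
\[
\frac C\ell\big(N^{3/2}N^{1/2}+N^{1/2}N^{1/2}\big)\le CN .
\]
Dividing by $\mu_N\ge\ell$ proves (c).
\end{proof}

\section{Diffusion coefficient}\label{sec:coeff}

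Here and in the next section we use the bracket
\begin{equation}\label{lie}
[A_x,A_{x+1}]=V''(r_{x+1})R_x .
\end{equation}
We also use that $A_x$ reverses the parity in $p_x$ and preserves the parity in every other velocity.

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
(i) Let $\bar\gamma=\gamma_2+2\gamma_3$. Then $-Sp_0=\bar\gamma p_0$, so $\zeta_{\bar r}=-\B p_0=-\bar\gamma^{-1}\nabla_0\Gamma_{p_0}$. By \eqref{Bdef},
\[
\la\B g,\zeta_{\bar r}\ra=-\bar\gamma^{-1}\lla g,p_0\rra\quad\text{for odd local }g .
\]
For even $F\in\Cy$ we have $\lla AF,p_0\rra=-\lla F,V'(r_1)-V'(r_0)\rra=0$. So $\zeta_{\bar r}\perp\mathcal G$, that is $\xi_{\bar r}=\zeta_{\bar r}$. The choice $g=W^{\bar r}$ gives $K(\bar r)=1/(\beta\bar\gamma)$. The choice $g=W^{\bar\E}$ gives $\la\xi_{\bar\E},\xi_{\bar r}\ra=0$, because $\la V'(r_1)\ra=0$.

(ii) Let $F\in\Cy$ be even and real, and let $\epsilon^2$ be the expression in braces in \eqref{K} for $h=\bar\E$. We bound $\epsilon$ from below, uniformly in $F$. Consider the formal sum $\Xi=\sum_yy\,\E_y+\Gamma_F$. Its scalar product with a centered local function is a finite sum. We have $\nabla_x\Xi=\tau_x\nabla_0(\E_1+\Gamma_F)$, so $\|\nabla_x\Xi\|\le\epsilon$. For $w=p_1^2-p_0^2$ we have $\lla F,w\rra=0$, and hence
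\[
\la\Xi,w\ra=\beta^{-2}.
\]

If $\gamma_2>0$, write $w=-R_0(p_0p_1)$. If $\gamma_1>0$, write $w=(X_1-Y_0)\big((p_0+p_1)r_1\big)$, as in \cite{OS}. In both cases an integration by parts gives $\beta^{-2}\le C\epsilon$.

For flips alone, let $G=p_0p_1/V''(r_1)$ and $g=A_0G-A_1G$. Under our hypotheses $g$ is an odd element of $\HH^2$. The function $A_0G$ is odd in $p_1$ only, and $A_1G$ is odd in $p_0$ only. By \eqref{lie},
\[
A_1A_0G-A_0A_1G=-V''(r_1)R_0G=w .
\]
Every other term $A_xA_0G$ or $A_xA_1G$ of $Ag$ is odd in $p_x$. Thus $Ag=w+\sum_x\psi_x$, a finite sum with $\psi_x=\pi_x\psi_x\in L^2(\nu)$. Since $A_x\sum_yy\,\E_y=\tau_xW^{\bar\E}$,
\[
\lla W^{\bar\E}+AF,g\rra=-\la\Xi,Ag\ra=-\beta^{-2}-\sum_x\la\pi_x\Xi,\psi_x\ra .
\]
The left side is at most $\epsilon\|\nabla_0\Gamma_g\|$ in absolute value, and the last sum is at most $C\epsilon$. Again $\beta^{-2}\le C\epsilon$.
\end{proof}

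\section{Conserved quantities}\label{sec:cons}

\begin{proof}[Proof of Proposition \ref{prop:cons}]
By (a), on functions of the sites in an interval $\Lambda$ we have $\varphi=\la\varphi_\Lambda,\cdot\ra$ for a centered $\varphi_\Lambda\in L^2(\nu)$ depending on these sites.

\medskip\noindent\textbf{Step 1. Invariance under each $A_x$.}
By (b) and density, $\varphi$ vanishes on every local function that is odd in some velocity. Write $w\in\Cy$ as $\sum_Iw_I$, where $w_I$ is odd in $p_y$ for $y\in I$ and even in the other velocities. The function $A_yw_I$ is even in all velocities only if $I=\{y\}$. Hence
\begin{equation}\label{Ax}
\varphi(A_xw)=\varphi(A_xw_{\{x\}})=\varphi(Aw_{\{x\}})=0 .
\end{equation}

\medskip\noindent\textbf{Step 2. Invariance under rotations.}
Let $\Lambda\supset\{x,x+1,x+2\}$, so that $A_x$ and $A_{x+1}$ preserve $C_c^\infty(\R^{2\Lambda})$. Let $O\subset\R^{2\Lambda}$ be the open set where $V''(r_{x+1})\neq0$. For $w\in C_c^\infty(O)$, \eqref{lie} and \eqref{Ax} give
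\[
\varphi(R_xw)=\varphi\big([A_x,A_{x+1}](w/V''(r_{x+1}))\big)=0 .
\]
The set $O$ is invariant under the flow of $R_x$, and it has full measure by (V1). So $\varphi$ is invariant under the rotations of $(p_x,p_{x+1})$. Combining rotations with flips, we see that $\varphi$ is invariant under finite permutations of the velocities.

\medskip\noindent\textbf{Step 3. A counting argument.}
Suppose that for every $m$ there are $m^2$ orthonormal functions, all depending on an interval of length at most $Cm$, on which $\varphi$ takes the same value $c$. Applying (a) to their sum gives $m^2|c|\le Cm^{3/2}$, so $c=0$. We use this twice.

First, let $f$ be a centered local function of the velocities and $g$ a centered local function of the stretches. By permutation and translation invariance, $\varphi(\tau_xf\,\tau_yg)=\varphi(fg)$ for all $x,y$. Letting $x$ and $y$ each run over $m$ well separated values, we get $\varphi(fg)=0$.

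Second, consider a product of centered functions of $d\ge2$ distinct single velocities. By permutations, two of the factors can be moved independently to $m$ positions each. So $\varphi$ vanishes on such a product.

Products of centered functions of single coordinates, together with the constants, span a dense subspace of $L^2$. We conclude that
\[
\varphi_\Lambda=\sum_{x\in\Lambda}\psi(p_x)+\tilde\varphi_\Lambda(r)
\]
for some function $\psi$ independent of $\Lambda$, where $\tilde\varphi_\Lambda$ depends on the stretches only.

\medskip\noindent\textbf{Step 4. Conclusion.}
Rotation invariance gives $p_0\psi'(p_1)=p_1\psi'(p_0)$ in the sense of distributions. So $\psi'(p)=bp$ for a constant $b$. The functional $\lla\bar\E,\cdot\rra$ satisfies all the hypotheses of the proposition. Subtracting $b$ times this functional, we may assume that $\varphi_\Lambda$ depends only on the stretches.

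For $x,x+1\in\Lambda$, \eqref{Ax} now reads $p_x(\partial_{r_x}-\partial_{r_{x+1}})\varphi_\Lambda=0$ in the sense of distributions. So $\varphi_\Lambda$ is a function of $\sum_{x\in\Lambda}r_x$, and $\varphi$ is invariant under finite permutations of the stretches. The second argument of Step 3 then gives $\varphi_\Lambda=\sum_{x\in\Lambda}\tilde\psi(r_x)$. Since $\tilde\psi'(r_0)=\tilde\psi'(r_1)$, the function $\tilde\psi$ is affine. Thus $\varphi=a\lla\bar r,\cdot\rra$ for a constant $a$. If $\gamma_1>0$, hypothesis (b) gives $0=X_x\varphi_\Lambda=ap_x$, so $a=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014), 1179--1234.

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

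\bibitem{Be} C. Bernardin, \emph{Hydrodynamics for a system of harmonic oscillators perturbed by a conservative noise}, Stochastic Process. Appl. 117 (2007), 487--513.

\bibitem{BO05} C. Bernardin, S. Olla, \emph{Fourier's law for a microscopic model of heat conduction}, J. Stat. Phys. 121 (2005), 271--289.

\bibitem{BO11} C. Bernardin, S. Olla, \emph{Transport properties of a chain of anharmonic oscillators with random flip of velocities}, J. Stat. Phys. 145 (2011), 1224--1255.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in Mathematical Physics 2000, Imperial College Press, 2000.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{Do} B. Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, Comm. Math. Phys. 391 (2022).

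\bibitem{ES} C. Erignoux, M. Simon, \emph{Equilibrium fluctuations for the disordered harmonic chain perturbed by an energy conserving noise}, arXiv:1402.3617.

\bibitem{EK} S. N. Ethier, T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz, \emph{Stationary states of random Hamiltonian systems}, Probab. Theory Related Fields 99 (1994), 211--236.

\bibitem{FNO} J. Fritz, K. Nagy, S. Olla, \emph{Equilibrium fluctuations for a system of harmonic oscillators with conservative noise}, J. Stat. Phys. 122 (2006), 399--415.

\bibitem{GGM} A. Giunti, C. Gu, J.-C. Mourrat, \emph{Quantitative homogenization of interacting particle systems}, arXiv:2011.06366.

\bibitem{GMN} C. Gu, J.-C. Mourrat, M. Nitzschner, \emph{Quantitative equilibrium fluctuations for interacting particle systems}, arXiv:2401.10080.

\bibitem{HO} K. Hayashi, S. Olla, \emph{Nonlinear fluctuations for a chain of weakly anharmonic oscillators with stochastic perturbation}, arXiv:2510.12922.

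\bibitem{He} F. Hern\'andez, \emph{Equilibrium fluctuations for a nongradient energy conserving stochastic model}, arXiv:1006.5861.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{KLO} T. Komorowski, C. Landim, S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.

\bibitem{KOS18} T. Komorowski, S. Olla, M. Simon, \emph{Macroscopic evolution of mechanical and thermal energy in a harmonic chain with random flip of velocities}, Kinet. Relat. Models 11 (2018), 615--645.

\bibitem{KOS26} T. Komorowski, S. Olla, M. Simon, \emph{The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators}, arXiv:2609.11229.

\bibitem{LOS} C. Liverani, S. Olla, M. Sasada, \emph{Diffusive scaling in energy Ginzburg--Landau dynamics}, arXiv:1509.06116.

\bibitem{Ol} S. Olla, \emph{Role of conserved quantities in Fourier's law for diffusive mechanical systems}, C. R. Physique 20 (2019), 429--441.

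\bibitem{OS} S. Olla, M. Sasada, \emph{Macroscopic energy diffusion for a chain of anharmonic oscillators}, Probab. Theory Related Fields 157 (2013), 721--775; arXiv:1109.5297.

\bibitem{OX} S. Olla, L. Xu, \emph{Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit}, arXiv:1808.00306.

\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals, Pitman Res. Notes Math. 283, 1993, 75--128.

\end{thebibliography}
\end{document}
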